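\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\spin}{\mathrm{Spin}}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Int}{int}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
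\newtheorem*{claim}{Claim}

\begin{document}

\title{Codimension one embeddings of $4$-manifolds in the $5$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K40, 57R40; Secondary 03D35}
\keywords{4-manifold, embedding, spin bordism, undecidability}

\begin{abstract}
We characterise the closed, smooth $4$-manifolds that embed in $S^5$. The criterion involves two homomorphisms from the fundamental group, the spin bordism classes they define, and two Lagrangians of the intersection form. It implies that a smooth $4$-manifold with a locally flat embedding in $S^5$ also has a smooth one.

If $M$ embeds after connected sum with some number of copies of $S^2\times S^2$, we prove that one copy is enough. We construct an $M$ for which that copy is needed.

As an application, we show that no algorithm decides whether a closed $4$-manifold embeds in $\R^5$, even for a fixed free abelian fundamental group.
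\end{abstract}

\maketitle

\section{Introduction}

A closed, connected $4$-manifold that embeds in $S^5$, or equivalently in $\R^5$, is spin and has signature zero. For smooth, orientable $4$-manifolds these two conditions characterise embeddability in $S^6$ \cite{CS79,Rub82}. Cochran \cite{Coc84a,Coc84b} took up the problem of which $4$-manifolds embed in $S^5$, and found that the two conditions suffice for many fundamental groups but not for all.

In this article we give a necessary and sufficient condition that holds for every fundamental group. Throughout, $M$ is a closed, connected, oriented, smooth $4$-manifold and $\pi:=\pi_1(M)$. Homology has integer coefficients unless we say otherwise.

\begin{definition}\label{def:splitting}
A \emph{splitting} of $M$ consists of a spin structure $\mathfrak{s}$ on $M$ and homomorphisms $\varphi_i\colon\pi\to G_i$ to finitely presented groups, for $i=0,1$, with the following properties. Write $c_i\colon M\to BG_i$ for the map determined by $\varphi_i$.
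\begin{enumerate}[(S1)]
\item The pushout of $G_0\leftarrow\pi\to G_1$ is the trivial group.
\item The map $(c_0,c_1)_*\colon H_j(M)\to H_j(G_0)\oplus H_j(G_1)$ is bijective for $j=1$ and surjective for $j=2$.
\item $[M,\mathfrak{s},c_i]=0\in\Omega_4^{\spin}(BG_i)$ for $i=0,1$.
\end{enumerate}
The splitting is \emph{Lagrangian} if in addition:
\begin{enumerate}[(S1)]
\setcounter{enumi}{3}
\item $H_2(M)=L_0+L_1$ for subgroups $L_i$ such that $(c_i)_*(L_i)=0$ and the intersection form vanishes on $L_i$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}[(a)]
\item $M$ embeds smoothly in $S^5$.
\item $M$ has a locally flat topological embedding in $S^5$.
\item $M$ has a Lagrangian splitting.
\end{enumerate}
\end{theorem}

In particular, embeddability in $S^5$ does not depend on the smooth structure, and from now on we simply say that $M$ \emph{embeds}. When $\pi$ is finite or nilpotent, the groups $G_i$ can be taken to be nilpotent quotients of $\pi$ (Proposition~\ref{prop:nilpotent}). For finite $\pi$ there are therefore only finitely many splittings to examine.

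\begin{remark}
By Ancel and Cannon \cite{AC79}, see also \cite[Chapter~7]{DV09}, every topological embedding of a closed $4$-manifold in $S^5$ can be approximated by locally flat ones. So the words `locally flat' may be deleted from (b). We will not use this.
\end{remark}

\subsection{Stable embeddings}

Conditions (S1)--(S3) are unaffected by connected sum with $S^2\times S^2$. Our next two results describe how far they are from guaranteeing an embedding.

\begin{theorem}\label{thm:stable}
The following are equivalent.
\begin{enumerate}[(a)]
\item $M\# k(S^2\times S^2)$ embeds for some $k\geq0$.
\item $M$ has a splitting.
\item $M\#(S^2\times S^2)$ embeds.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:example}
There is a closed, smooth $4$-manifold $M$, with $b_1(M)=1$ and $b_2(M)=2$, such that $M\#(S^2\times S^2)$ embeds but $M$ does not.
\end{theorem}

Thus (S4) cannot be omitted from Theorem~\ref{thm:main}. In the example, the intersection form has exactly two Lagrangians. Cohomology modulo $3$ assigns them to the two complementary regions in one way, and cohomology modulo $7$ assigns them in the opposite way.

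Of the four conditions, only (S3) refers to more than the homotopy type of $M$. We leave the following open.

\begin{question}
If two closed, smooth $4$-manifolds are homotopy equivalent and one of them embeds in $S^5$, must the other?
\end{question}

\subsection{The embedding problem for fundamental group \texorpdfstring{$\Z^r$}{Zr}}

Theorem~\ref{thm:main} is a criterion and not an algorithm. We use it to prove that there is no algorithm.

\begin{theorem}\label{thm:undecidable}
There is an integer $r$ such that no algorithm decides, given a combinatorial triangulation of a closed spin $4$-manifold with signature zero and fundamental group $\Z^r$, whether that manifold embeds in $\R^5$.
\end{theorem}

The source of the undecidability is Hilbert's tenth problem, which we encode in the fourfold cup product on $H^1$.

\subsection{Earlier work}

The closest earlier work is Cochran's. In \cite{Coc84a} he proved that a spin $4$-manifold of signature zero embeds if, for instance, its first homology is a sum of at most two cyclic groups, or its fundamental group is a free product of cyclic groups. In \cite{Coc84b} he gave examples that embed in $\R^6$ but not in $\R^5$. The idea of constructing the complementary regions as spin null-bordisms over a pair of groups should be credited to him. Accordingly we claim no novelty for conditions (S1)--(S3), nor for the equivalence of (a) and (b) in Theorem~\ref{thm:stable}. We quote these two papers from memory, and none of our proofs depends on them. What we believe to be new is the unstable criterion with its consequence for smoothing, the sharp bound of one stabilisation, and the undecidability.

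Spin bordism over $BG$ governs stable questions about $4$-manifolds by work of Kreck \cite{Kre99}. We use the filtration of $\Omega_4^{\spin}(BG)$ studied by Teichner \cite{Tei92} and by Kasprowski, Powell and Teichner \cite{KPT}, and also the $1$-skeleton sum as it appears in \cite{KPT}. Describing surgeries on $2$-spheres in a $5$-manifold by pairs of Lagrangians is Wall's method \cite[Chapter~6]{Wal99}. The extra difficulty here is that the surgeries must avoid $M$.

Matou\v{s}ek, Tancer and Wagner \cite{MTW11} showed that PL embeddability of $4$-dimensional simplicial complexes in $\R^5$ is undecidable. Hilbert's tenth problem was applied to embeddings of manifolds by Nabutovsky and Weinberger \cite{NW99}. Manin and Weinberger \cite{MW} used it to show that smooth embeddability of manifolds with boundary in Euclidean space is undecidable in a range of even codimensions, and they left open the case of closed manifolds.

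\subsection*{Organisation}
Section~\ref{sec:background} collects background. Theorems~\ref{thm:main}, \ref{thm:stable}, \ref{thm:example} and~\ref{thm:undecidable} are proved in Sections~\ref{sec:criterion}, \ref{sec:stable}, \ref{sec:example} and~\ref{sec:undecidable} respectively.

\section{Background}\label{sec:background}

\subsection{Spin bordism}

For $q=0,\dots,4$ the groups $\Omega_q^{\spin}$ are $\Z$, $\Z/2$, $\Z/2$, $0$, $\Z$, and the last one is detected by the signature. So for a connected CW complex $Y$, the reduced group $\wt\Omega_4^{\spin}(Y)$ consists of the classes of signature zero. Note that $\wt\Omega_4^{\spin}(S^1)\cong\Omega_3^{\spin}=0$. The Atiyah--Hirzebruch spectral sequence gives the following; see \cite[Section~2.1]{KPT}.

\begin{lemma}\label{lem:filtration}
The kernel of the map $\wt\Omega_4^{\spin}(Y)\to H_4(Y)$, $[M,c]\mapsto c_*[M]$, is an extension of a subquotient of $H_3(Y;\Z/2)$ by a subquotient of $H_2(Y;\Z/2)$. In particular it is annihilated by $4$, and it is trivial if $Y=BG$ for a finite group $G$ of odd order.
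\end{lemma}

We will also use surgery below the middle dimension \cite[Theorem~1.2]{Wal99}. If $G$ is finitely presented, a compact spin manifold over $BG$ of dimension at least four can be changed, by spin surgeries over $BG$ in its interior, into a connected one whose map to $BG$ is an isomorphism on fundamental groups.

\subsection{Topological null-bordisms}

The next lemma is known; compare \cite{Tei92} and \cite[Section~2.2]{KPT}. We include a proof. Recall that $TOP/O$ is $2$-connected \cite{KS77}, so smooth and topological spin structures on a smooth manifold correspond.

\begin{lemma}\label{lem:top}
If a closed, smooth, spin $4$-manifold over a connected CW complex $Y$ bounds a compact topological spin $5$-manifold over $Y$, then it is trivial in $\Omega_4^{\spin}(Y)$.
\end{lemma}

\begin{proof}
The signature vanishes, so the class lies in $\wt\Omega_4^{\spin}(Y)$. Let $E$ be the cofibre of the map of Thom spectra $M\spin\to MTop\spin$. By the Pontryagin--Thom construction the class maps to zero in $MTop\spin_4(Y)$. Hence it lies in the image of the boundary map $\partial\colon\wt E_5(Y)\to\wt\Omega_4^{\spin}(Y)$.

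Since $TOP/O$ is $2$-connected, $E$ is $3$-connected, and so $\wt E_5(Y)\cong H_1(Y;\pi_4E)$. This group is generated by the images of $\wt E_5(S^1)$ under maps $S^1\to Y$. As $\wt\Omega_4^{\spin}(S^1)=0$, naturality gives $\partial=0$.
\end{proof}

\subsection{Lattices}

A \emph{Lagrangian} in a unimodular symmetric lattice is a subgroup that equals its own orthogonal complement. Equivalently, it is an isotropic direct summand of half rank. Let $\HH$ be the lattice with basis $e,f$, where $e\cdot e=f\cdot f=0$ and $e\cdot f=1$. A lattice is \emph{hyperbolic} if it is an orthogonal sum of copies of $\HH$. We need four standard facts.
\begin{enumerate}[(L1)]
\item An even unimodular lattice with a Lagrangian is hyperbolic, and each of its Lagrangians is spanned by the vectors $e_j$ of some hyperbolic basis $\{e_j,f_j\}$. In particular each Lagrangian has a Lagrangian complement.
\item In a hyperbolic lattice of rank at least four, primitive vectors with the same square are related by an isometry \cite{Wal62}. So a primitive vector $w$ has the form $e_1+nf_1$ in some hyperbolic basis, and there is a vector $u$ with $u\cdot u=0$ and $u\cdot w=1$.
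\item Every isometry of the intersection form of $\#_a(S^2\times S^2)$ is induced by a diffeomorphism \cite{Wal64}.
\item For a compact, oriented $5$-manifold $V$, the kernel of $H_2(\partial V)/\Tors\to H_2(V)/\Tors$ is a Lagrangian. Indeed it is a direct summand, and it is rationally a Lagrangian by Poincar\'e--Lefschetz duality.
\end{enumerate}

\section{The embedding criterion}\label{sec:criterion}

In this section we prove Theorem~\ref{thm:main}. After checking that the conditions are necessary, we use a splitting to place $M$ inside a simply connected $5$-manifold with two standard boundary components. Condition (S4) then tells us how to cap these off to obtain $S^5$.

\subsection{Necessity}

Suppose that $M$ has a locally flat embedding in $S^5$. By \cite{Bro62}, $S^5=A_0\cup_MA_1$, where the $A_i$ are compact, connected topological manifolds with boundary $M$. Say that a cohomology class of $M$ is \emph{on side $i$} if it is restricted from $A_i$. We record the following for later use.

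\begin{lemma}\label{lem:sides}
For $j=1,2$ and any coefficients, $H^j(M)$ is the direct sum of its two sides. Each side is closed under cup products, Bocksteins and change of coefficients. A class of degree four on either side evaluates to zero on $[M]$.
\end{lemma}

\begin{proof}
Use the Mayer--Vietoris sequence, naturality, and the vanishing of $[M]$ in $H_4(A_i)$.
\end{proof}

\begin{proposition}\label{prop:necessity}
If $M$ has a locally flat embedding in $S^5$, then it has a Lagrangian splitting.
\end{proposition}

\begin{proof}
Let $G_i:=\pi_1(A_i)$, which is finitely presented, and let $\varphi_i$ be induced by inclusion. Van Kampen's theorem gives (S1). The Mayer--Vietoris sequence gives $H_j(M)\cong H_j(A_0)\oplus H_j(A_1)$ for $j=1,2$. Since $H_2(A_i)\to H_2(G_i)$ is onto, (S2) follows. The subgroups $L_i:=\ker(H_2(M)\to H_2(A_i))$ satisfy (S4). Finally, the spin structure of $S^5$ induces one on $M$, for which $A_0$ and $A_1$, suitably oriented, are topological spin null-bordisms over $BG_0$ and $BG_1$. Now (S3) follows from Lemma~\ref{lem:top}.
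\end{proof}

\subsection{Shells}

\begin{definition}
A \emph{shell} is a compact, oriented, simply connected, smooth $5$-manifold $V$ such that $\partial V=\Sigma_0\sqcup\Sigma_1$, each $\Sigma_i$ is diffeomorphic to $\#_{a_i}(S^2\times S^2)$ for some $a_i\geq1$, and $H_2(\partial V)\to H_2(V)$ is onto. We write $P_i:=H_2(\Sigma_i)$, with the intersection form given by the boundary orientation.
\end{definition}

\begin{lemma}\label{lem:shell}
Let $V$ be a shell.
\begin{enumerate}[(i)]
\item The group $H_2(V)$ is free, and $\Gamma:=\ker(P_0\oplus P_1\to H_2(V))$ is a Lagrangian.
\item If there are Lagrangians $F_i\subseteq P_i$ whose images together generate $H_2(V)$, then $V$ embeds smoothly in $S^5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H_2(\partial V)\to H_2(V)$ is onto and $H_1(\partial V)=0$, we have $H^3(V)\cong H_2(V,\partial V)=0$. So $H_2(V)$ is torsion-free, and (i) follows from (L4).

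For (ii), let $U_i:=\natural_{a_i}(S^2\times D^3)$. By (L1) and (L3) there is a diffeomorphism $\partial U_i\to\Sigma_i$ that takes $\ker(H_2(\partial U_i)\to H_2(U_i))$ onto $F_i$. Use these diffeomorphisms to form the closed manifold $X:=U_0\cup V\cup U_1$. It is simply connected, and $H_2(X)$ is the quotient of $H_2(V)$ by the images of $F_0$ and $F_1$, which is zero. By duality $X$ is a homotopy $5$-sphere, so it is diffeomorphic to $S^5$ \cite{Sma62,KM63}.
\end{proof}

\begin{proposition}\label{prop:shell}
Suppose that $M$ has a splitting. Then there is a shell $V=V_0\cup_MV_1$, with $V_i$ connected and $\partial V_i=\Sigma_i\sqcup M$, such that $c_i$ extends over $V_i$ and induces an isomorphism
\begin{equation}\label{eq:coker}
\coker\big(P_i\to H_2(V_i)\big)\xrightarrow{\ \cong\ }H_2(G_i).
\end{equation}
\end{proposition}

\begin{proof}
By (S3) and surgery, choose a connected spin null-bordism $A_i$ of $M$ over $BG_i$ with $\pi_1(A_i)\cong G_i$. By Hopf's theorem, $H_2(A_i)\to H_2(G_i)$ is onto and its kernel is the image of the Hurewicz map. This kernel is finitely generated, so we may represent a nonempty generating set by disjoint embedded $2$-spheres in $\Int A_i$. Their normal bundles are trivial because $A_i$ is spin. Join their tubular neighbourhoods along arcs to obtain a submanifold $U_i\cong\natural_{a_i}(S^2\times D^3)$. Put $V_i:=A_i\sm\Int U_i$ and $\Sigma_i:=\partial U_i$.

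Both $U_i$ and $\Sigma_i$ are simply connected. Hence $\pi_1(V_i)\cong G_i$, and by excision
\[
\coker\big(P_i\to H_2(V_i)\big)\cong H_2(V_i,\Sigma_i)\cong H_2(A_i,U_i)\cong H_2(G_i).
\]
By (S1), $V:=V_0\cup_MV_1$ is simply connected. By (S2) in degree one, the Mayer--Vietoris sequence shows that
\begin{equation}\label{eq:MV}
H_2(V)\cong\coker\big(H_2(M)\to H_2(V_0)\oplus H_2(V_1)\big).
\end{equation}
The quotient of this group by the image of $P_0\oplus P_1$ is the cokernel of $H_2(M)\to H_2(G_0)\oplus H_2(G_1)$. That is zero by (S2), so $V$ is a shell.
\end{proof}

\subsection{Sufficiency}

We will choose the Lagrangians $F_0$ and $F_1$ one after the other, using the following lemma twice.

\begin{lemma}\label{lem:reduction}
Let $P$ and $N$ be hyperbolic lattices, and let $j\colon P\oplus N\to Q$ be a surjection whose kernel $\Gamma$ is a Lagrangian. Let $\Lambda\subseteq N$ be a Lagrangian with $j(P\oplus\Lambda)=Q$. Then there is a Lagrangian $F\subseteq P$ such that $j$ maps $F\oplus\Lambda$ isomorphically onto $Q$. Moreover
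\[
\Lambda':=\{n\in N\mid j(n)\in j(F)\}
\]
is a Lagrangian complement of $\Lambda$ in $N$.
\end{lemma}

\begin{proof}
Let $P$ and $N$ have ranks $2a$ and $2k$, so that $Q$ is free of rank $a+k$. Then $\Gamma':=\Gamma\cap(P\oplus\Lambda)$ is a direct summand of $P\oplus\Lambda$ of rank $a$.

We have $\Gamma+(P\oplus\Lambda)=P\oplus N$. Reduce this equation modulo a prime $p$ and take orthogonal complements, to see that $(\Gamma\otimes\F_p)\cap(\Lambda\otimes\F_p)=0$. Thus the projection $\Gamma'\to P$ is injective modulo every prime. So it is injective and its image $J$ is a direct summand of rank $a$. Since $\Gamma$ and $\Lambda$ are isotropic, so is $J$. Let $F$ be a Lagrangian complement of $J$. Then $P\oplus\Lambda=\Gamma'\oplus F\oplus\Lambda$, which proves the first statement.

The subgroup $\Lambda'$ is the kernel of the map $N\to Q/j(F)$, which restricts to an isomorphism on $\Lambda$. So $\Lambda'$ is a complement of $\Lambda$. Given $n,n'\in\Lambda'$, choose $f,f'\in F$ with $(f,n),(f',n')\in\Gamma$. Then $n\cdot n'=-f\cdot f'=0$.
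\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (a) implies (b), and (b) implies (c) by Proposition~\ref{prop:necessity}. Assume (c), and let $V$ be the shell from Proposition~\ref{prop:shell}. Put
\[
N:=H_2(M)/\Tors\qquad\text{and}\qquad Q_i:=H_2(V_i)/\Tors,
\]
and let $\Lambda_i$ be the image of $L_i$ in $N$. The $\Lambda_i$ are isotropic, so each has at most half the rank of $N$. As they generate $N$, they are complementary Lagrangians. The form on $N$ is even because $M$ is spin, so $N$ is hyperbolic.

Let $j_i\colon P_i\oplus N\to Q_i$ be induced by the inclusion of $\partial V_i$. By \eqref{eq:coker} and (S2) it is onto. By (L4) its kernel is a Lagrangian, where the form on $N$ has the sign given by the boundary orientation. By \eqref{eq:coker} and (S4),
\begin{equation}\label{eq:dies}
j_i(\Lambda_i)\subseteq j_i(P_i).
\end{equation}

It follows from \eqref{eq:dies} that $j_0(P_0\oplus\Lambda_1)=Q_0$. Lemma~\ref{lem:reduction} provides Lagrangians $F_0\subseteq P_0$ and $\Lambda_0'\subseteq N$ such that
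\[
Q_0=j_0(F_0\oplus\Lambda_1),\qquad j_0(\Lambda_0')\subseteq j_0(F_0),\qquad N=\Lambda_0'\oplus\Lambda_1.
\]
By the last equation and \eqref{eq:dies}, $j_1(P_1\oplus\Lambda_0')=Q_1$. So a second application of the lemma provides a Lagrangian $F_1\subseteq P_1$ with $Q_1=j_1(F_1\oplus\Lambda_0')$.

Since $H_2(V)$ is free, the maps from $H_2(M)$ and $H_2(V_i)$ to $H_2(V)$ factor through $N$ and $Q_i$. By \eqref{eq:MV}, the images of $Q_0$ and $Q_1$ generate $H_2(V)$. Consider the quotient of $H_2(V)$ by the images of $F_0$ and $F_1$. In this quotient $\Lambda_0'$ dies, because $j_0(\Lambda_0')\subseteq j_0(F_0)$. Hence $Q_1$ dies, and with it all of $N$. Hence $Q_0$ dies too, and the quotient is zero. By Lemma~\ref{lem:shell}, $V$ embeds smoothly in $S^5$, and therefore so does $M$.
\end{proof}

\subsection{Finite and nilpotent fundamental groups}

Write $\gamma_cG$ for the $c$th term of the lower central series of a group $G$.

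\begin{proposition}\label{prop:nilpotent}
Suppose that $\gamma_c\pi=\gamma_{c+1}\pi$ for some $c\geq2$. If $M$ has a splitting, then it has one in which each $\varphi_i$ is a surjection onto a nilpotent group. The same holds for Lagrangian splittings.
\end{proposition}

\begin{proof}
Since $\varphi_i$ is onto on $H_1$, the group $\pi$ maps onto every nilpotent quotient of $G_i$. Hence $\gamma_cG_i=\gamma_{c+1}G_i$. The group $G_i':=G_i/\gamma_cG_i$ is finitely generated and nilpotent, so it is finitely presented. The five-term exact sequence shows that $H_j(G_i)\to H_j(G_i')$ is bijective for $j=1$ and surjective for $j=2$. So (S2) survives when we replace $G_i$ by $G_i'$. The other conditions pass to any quotients.
\end{proof}

\section{One stabilisation suffices}\label{sec:stable}

Without (S4), the Lagrangians required by Lemma~\ref{lem:shell} need not exist. We show that they do exist once a copy of $S^2\times S^2$ has been added along an arc running across the shell.

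For $i=0,1$ let $\HH_i$ be a hyperbolic plane with hyperbolic basis $e_i',f_i'$, and consider the Lagrangian
\[
\Delta:=\langle e_0'+e_1',\ f_0'-f_1'\rangle\subseteq\HH_0\oplus\HH_1.
\]

\begin{lemma}\label{lem:complement}
Let $P_0$ and $P_1$ be nonzero hyperbolic lattices, and let $\Gamma\subseteq P_0\oplus P_1$ be a Lagrangian. Then there are Lagrangians $F_i\subseteq P_i\oplus\HH_i$ such that $F_0$, $F_1$, $\Gamma$ and $\Delta$ generate $P_0\oplus\HH_0\oplus P_1\oplus\HH_1$.
\end{lemma}

\begin{proof}
We use induction on the rank. Suppose first that both $P_i$ have rank two, with hyperbolic bases $e_i,f_i$. Identify $x_0e_0+y_0f_0+x_1e_1+y_1f_1$ with the matrix $\left(\begin{smallmatrix}x_0&x_1\\-y_1&y_0\end{smallmatrix}\right)$. The square of a vector is then twice its determinant. A rational plane of singular $2\times2$ matrices consists of all the matrices whose rows lie on a given line, or of all those whose columns do. So, after replacing $(e_1,f_1)$ by $(-f_1,-e_1)$ if necessary,
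\[
\Gamma=\langle ae_0+be_1,\ bf_0-af_1\rangle
\]
for some coprime integers $a$ and $b$. Choose integers $c$ and $d$ with $ad-bc=1$, and define
\[
F_0:=\langle ce_0+de_0',\ df_0-cf_0'\rangle,\qquad F_1:=\langle e_1+e_1',\ f_1-f_1'\rangle.
\]
These are Lagrangians. Modulo $F_1+\Delta$ we have $e_0'=-e_1'=e_1$ and $f_0'=f_1'=f_1$. The generators of $\Gamma$ and $F_0$ then become
\[
ae_0+be_1,\qquad ce_0+de_1,\qquad bf_0-af_1,\qquad df_0-cf_1,
\]
and these span $\langle e_0,e_1,f_0,f_1\rangle$ because $ad-bc=1$.

Now suppose that one of the lattices has rank at least four. We treat the case that it is $P_0$; the argument for $P_1$ is the same. For each prime $p$, the subspace $\Gamma\otimes\F_p$ is isotropic and has more than half the dimension of $P_1\otimes\F_p$, so it is not contained in $P_1\otimes\F_p$. Thus the projection $\Gamma\to P_0$ is nonzero modulo every prime. By the Smith normal form, its image contains a primitive vector. By (L2) there are $u\in P_0$ and $\gamma\in\Gamma$ with $u\cdot u=0$ and $u\cdot\gamma=1$.

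The vectors $u$ and $\gamma$ span a hyperbolic plane in $P_0\oplus P_1$. Its orthogonal complement maps isometrically onto
\[
u^\perp/\Z u=P_0'\oplus P_1,\qquad\text{where }P_0':=(u^\perp\cap P_0)/\Z u.
\]
The lattice $P_0'$ is hyperbolic and nonzero. We have $\Gamma=\Z\gamma\oplus(\Gamma\cap u^\perp)$, and the second summand is a Lagrangian in that orthogonal complement. Let $\Gamma'\subseteq P_0'\oplus P_1$ be its image. By induction there are Lagrangians $F_0'\subseteq P_0'\oplus\HH_0$ and $F_1\subseteq P_1\oplus\HH_1$ as in the statement for $\Gamma'$. Let $F_0$ be the preimage of $F_0'$ in $(u^\perp\cap P_0)\oplus\HH_0$. It is a Lagrangian of $P_0\oplus\HH_0$ that contains $u$. So $F_0+F_1+\Gamma+\Delta$ contains the whole orthogonal complement of $u$. It also contains $\gamma$, and hence it is everything.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Assume (a). By Proposition~\ref{prop:necessity}, $M\#k(S^2\times S^2)$ has a splitting. The collapse map to $M$ is an isomorphism on fundamental groups, so the maps $c_i$ factor through it up to homotopy. Since $S^2\times S^2$ is a spin boundary, the same homomorphisms $\varphi_i$ give a splitting of $M$. Thus (a) implies (b). Clearly (c) implies (a).

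Assume (b), and let $V$ be the shell from Proposition~\ref{prop:shell}, with Lagrangian $\Gamma$. Choose an arc in $V$ from $\Sigma_0$ to $\Sigma_1$ with a tubular neighbourhood $[0,1]\times D^4$ that meets $M$ in $\{1/2\}\times D^4$. Replace this neighbourhood by $[0,1]\times((S^2\times S^2)\sm\Int D^4)$. The result $V'$ is simply connected and contains $M\#(S^2\times S^2)$. Its boundary components are $\Sigma_i\#(S^2\times S^2)$, and $H_2(V')\cong H_2(V)\oplus H_2(S^2\times S^2)$. So $V'$ is a shell.

The two new copies of $S^2\times S^2$ in $\partial V'$ have opposite boundary orientations. Let $e,f$ be a hyperbolic basis for the first copy. Then $(e_0',f_0'):=(e,f)$ and $(e_1',f_1'):=(-e,f)$ are hyperbolic bases for the two copies, and the Lagrangian of $V'$ is $\Gamma\oplus\Delta$. By Lemmas~\ref{lem:complement} and~\ref{lem:shell}, $V'$ embeds smoothly in $S^5$. This proves (c).
\end{proof}

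\section{An example that needs a stabilisation}\label{sec:example}

In this section we prove Theorem~\ref{thm:example}. Let $p:=3$ and $q:=7$. For $\ell\in\{p,q\}$, the form $a^2+b^2$ has no nontrivial zero over $\F_\ell$. We write $\beta$ for the Bockstein on $\F_\ell$-cohomology, and we identify classes of top degree with their values on the fundamental class.

\subsection{The construction}

Perform surgery with coefficient $\ell$ on two components of the Borromean rings, and remove an open tubular neighbourhood of the third. Call the result $E_\ell$. Then $H_1(E_\ell)\cong\Z\oplus(\Z/\ell)^2$, generated by the meridians, and $H_2(E_\ell)=0$. Let $x$ generate $H^1(E_\ell;\Z)$. Let $y_\ell,y_\ell'$ be the basis of $H^1(E_\ell,\partial E_\ell;\F_\ell)$ dual to the meridians of the two surgered components. We need two facts about products.

The third component bounds a genus one Seifert surface in the complement of the other two. This surface has a symplectic basis of curves homologous to their meridians, and it is dual to $\pm x$. Hence
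\begin{equation}\label{eq:triple}
x\,y_\ell\,y_\ell'=\pm1.
\end{equation}
Filling the third component back in gives surgery on an unlink, namely $L(\ell,1)\#L(\ell,1)$ up to orientation. So for $y=ay_\ell+by_\ell'$,
\begin{equation}\label{eq:anisotropic}
y\,\beta y=\pm(a^2+b^2),\quad\text{which is nonzero if }y\neq0.
\end{equation}
The class $x$ determines a degree one map $E_\ell\to S^1\times D^2$ that is a diffeomorphism on the boundary.

Let $M_0:=(S^1\times L(q,1))\#(S^2\times S^2)$. In the first summand, choose disjoint embedded circles $\lambda$ and $\mu$ representing generators of $\pi_1(S^1)$ and $\pi_1(L(q,1))$. Let $e:=[\mathrm{pt}\times S^2]$ and $f:=[S^2\times\mathrm{pt}]$. Thicken $\lambda$ and $\mu$ to disjoint solid tori, and tube their boundaries to two parallel copies of $S^2\times\mathrm{pt}$. We obtain disjoint tori $T_p$, from $\lambda$, and $T_q$, from $\mu$. Each represents $f$ and so has trivial normal bundle. Identify a tubular neighbourhood of $T_\ell$ with $S^1\times(S^1\times D^2)$, in such a way that the first circle is homotopic in $M_0$ to $\lambda$ or $\mu$ respectively, and the second circle is null-homotopic in $M_0$.

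Define $M$ by replacing these two neighbourhoods with $R_\ell:=S^1\times E_\ell$. The maps $E_\ell\to S^1\times D^2$ give a degree one map $h\colon M\to M_0$. It is split surjective on homology. By excision, the kernel of $h_*$ is the sum of the kernels for $R_p$ and $R_q$. This sum is $(\Z/p)^2\oplus(\Z/q)^2$ in degrees one and two, and zero otherwise. Hence
\[
H_1(M)\cong\Z\oplus\Z/q\oplus(\Z/p)^2\oplus(\Z/q)^2,
\]
and $h$ is an isomorphism on cohomology with coefficients in $\Q$ and in $\F_2$. In particular $b_1(M)=1$, $b_2(M)=2$, the signature of $M$ is zero, and $M$ is spin by Wu's formula.

\subsection{Cup products}

Let $t\in H^1(M;\Z)$ and $s\in H^1(M;\F_q)$ be the pull-backs of the classes dual to $\lambda$ and $\mu$. Let $\eta\in H^2(M;\Z)$ be the pull-back of the Poincar\'e dual of $e$. Its image in $H^2(M;\Z)/\Tors\cong\HH$ is a member of a hyperbolic basis.

Collapsing the complement of $R_\ell$ and then projecting gives a map $M\to E_\ell/\partial E_\ell$. We keep the names $y_\ell,y_\ell'$ for the pull-backs along this map, and write $\cY_\ell$ for their span. Then
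\[
H^1(M;\F_p)=\langle t\rangle\oplus\cY_p,\qquad H^1(M;\F_q)=\langle t,s\rangle\oplus\cY_q.
\]
Let $\theta\in H^1(R_\ell)$ be pulled back from the first factor. Up to sign,
\[
t|_{R_p}=\theta,\qquad t|_{R_q}=0,\qquad s|_{R_q}=\theta,\qquad\eta|_{R_\ell}=\theta x.
\]
The classes in $\cY_\ell$ and their Bocksteins are supported in $R_\ell$ and are pulled back from a $3$-complex. Together with \eqref{eq:triple}, \eqref{eq:anisotropic} and the cohomology ring of $S^1\times L(q,1)$, this gives the following.
\begin{enumerate}[(P1)]
\item $y_1y_2\,\beta y_3=0$ for all $y_1,y_2,y_3\in\cY_\ell$.
\item $t\,y\,\beta y\neq0$ for all nonzero $y\in\cY_p$.
\item $s\,y\,\beta y\neq0$ for all nonzero $y\in\cY_q$.
\item $t\,s\,\beta s\neq0$, while $t\,y=0$ and $t\,\beta y=0$ for all $y\in\cY_q$.
\item $(\eta+\tau)\,y_\ell\,y_\ell'\neq0$ for $\ell\in\{p,q\}$ and every torsion class $\tau\in H^2(M;\Z)$.
\end{enumerate}
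For (P5), note that $H^3(E_\ell,\partial E_\ell;\Z)$ is torsion-free. So $y_\ell y_\ell'$ is the reduction of an integral class, and its product with $\tau$ is zero.

\subsection{The manifold \texorpdfstring{$M$}{M} does not embed}

Suppose that $M$ embeds. We use Lemma~\ref{lem:sides} repeatedly. Since $H^1(M;\Z)=\Z t$, we may number the sides so that $t$ is on side $0$. Note that $\beta t=0$.

\begin{claim}
The space $\cY_p$ is on side $1$.
\end{claim}

By (P2), no nonzero element of $\cY_p$ is on side $0$, so side $0$ of $H^1(M;\F_p)$ is $\langle t\rangle$. Hence side $1$ has a basis of the form $v=y_p+at$, $v'=y_p'+a't$. Put $y:=av'-a'v=ay_p'-a'y_p$. This class lies in $\cY_p$ and is on side $1$. By (P1),
\[
0=v\,v'\,\beta y=t\,y\,\beta y.
\]
By (P2) we have $y=0$, that is $a=a'=0$. This proves the claim.

\begin{claim}
The space $\cY_q$ is on side $0$.
\end{claim}

Let $w=as+bt+y$ be on side $0$, with $y\in\cY_q$. By (P4), $0=t\,w\,\beta w=a^2\,t\,s\,\beta s$, so $a=0$. Thus side $0$ of $H^1(M;\F_q)$ is contained in $\langle t\rangle\oplus\cY_q$. So side $1$ contains a class $v=s+bt+y_0$ with $y_0\in\cY_q$. If side $1$ were larger than $\langle v\rangle$, it would contain a nonzero class $v'=b't+y$ with $y\in\cY_q$. Here $y\neq0$, because $t$ is on side $0$. But then (P1) and (P4) give
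\[
0=v\,v'\,\beta v'=s\,y\,\beta y,
\]
contrary to (P3). So side $1$ has dimension one, and side $0$ is all of $\langle t\rangle\oplus\cY_q$. This proves the claim.

The two sides decompose $H^2(M;\Z)/\Tors\cong\HH$ into two isotropic summands. These must be its only two Lagrangians. So there is a torsion class $\tau$ such that $\eta+\tau$ is on one of the sides. By the two claims, there is a prime $\ell\in\{p,q\}$ for which $\cY_\ell$ is on that same side. Then $(\eta+\tau)\,y_\ell\,y_\ell'=0$, contradicting (P5). Therefore $M$ does not embed.

\subsection{The manifold \texorpdfstring{$M$}{M} has a splitting}

Choose any spin structure on $M$ and a base point in $\partial R_q$. Put
\[
G_0:=\Z*(\Z/q)^2,\qquad G_1:=(\Z/p)^2\times\Z/q.
\]
Let $c_1\colon M\to BG_1$ be given by $(y_p,y_p',s)$. Represent $t$ by a map $M\to S^1$ that is constant on $R_q$, and represent $(y_q,y_q')$ by a map $M\to B(\Z/q)^2$ that is constant outside $R_q$. Together these two maps define $c_0\colon M\to S^1\vee B(\Z/q)^2=BG_0$.

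The classes $y_p,y_p',y_q,y_q'$ identify $\ker(h_*)\subseteq H_1(M)$ with $(\Z/p)^2\oplus(\Z/q)^2$. The classes $t,s$ identify the quotient $H_1(M_0)$ with $\Z\oplus\Z/q$. This gives (S2) in degree one. We have $H_2(G_0)\cong\Z/q$ and $H_2(G_1)\cong\Z/p$. By (P5), the Poincar\'e dual of $\eta$ has nonzero image in both. Since $p$ and $q$ are distinct primes, (S2) holds in degree two.

Loops in $R_q$ map onto the free factor $(\Z/q)^2$ of $G_0$, and loops in $M\sm\Int R_q$ map onto the free factor $\Z$. So $\varphi_0$ is surjective. The pushout is therefore a quotient of $G_1$, and hence abelian. Its abelianisation is trivial by (S2), which proves (S1).

Finally, $\wt\Omega_4^{\spin}(S^1)=0$ and $H_4(G_1)\cong H_4((\Z/p)^2)$. So by Lemma~\ref{lem:filtration}, (S3) holds provided that $[M]$ maps to zero in $H_4((\Z/\ell)^2)$ for $\ell=p,q$. It does, because the map $M\to B(\Z/\ell)^2$ factors up to homotopy through the $3$-complex $E_\ell/\partial E_\ell$.

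Thus $M$ has a splitting, and $M\#(S^2\times S^2)$ embeds by Theorem~\ref{thm:stable}. This completes the proof of Theorem~\ref{thm:example}.\qed

\section{The embedding problem for fundamental group \texorpdfstring{$\Z^r$}{Zr}}\label{sec:undecidable}

We first translate embeddability, for a class of manifolds with fundamental group $\Z^r$, into a property of an alternating form. We then show that this property is undecidable, and deduce Theorem~\ref{thm:undecidable}.

\subsection{Reduction to alternating forms}

\begin{definition}
An alternating $4$-form $\omega$ on a finitely generated free abelian group $L$ is \emph{bipartite} if $L=W\oplus W'$ for subgroups $W$ and $W'$ on each of which $\omega$ vanishes identically.
\end{definition}

Let $\omega_M$ be the form $(a,b,c,d)\mapsto\langle a\cup b\cup c\cup d,[M]\rangle$ on $H^1(M;\Z)$.

\begin{proposition}\label{prop:free-abelian}
Suppose that $M$ is spin, has signature zero and has fundamental group $\Z^r$, and that its class in $\Omega_4^{\spin}(B\Z^r)$ is divisible by $4$. Then $M\#(S^2\times S^2)$ embeds if and only if $\omega_M$ is bipartite.
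\end{proposition}

\begin{proof}
If there is an embedding, then the two sides of $H^1$ show that $\omega_M$ is bipartite, by Lemma~\ref{lem:sides}.

Conversely, suppose that $H^1(M;\Z)=W_0\oplus W_1$, with $\omega_M$ vanishing on each $W_i$. Put $G_i:=\Hom(W_i,\Z)$, so that $\pi=G_0\times G_1$, and let $\varphi_i$ be the projections. Condition (S1) is clear, and (S2) holds because $H_2(M)\to H_2(\pi)$ is onto. Write the bordism class of $M$ as $4\xi$, and let $\xi_i$ be the image of $\xi$ in $\wt\Omega_4^{\spin}(BG_i)$. The image of $4\xi_i$ in $H_4(G_i)\cong\Lambda^4G_i$ is the restriction of $\omega_M$ to $W_i$, which is zero. As $H_4(G_i)$ is torsion-free, the image of $\xi_i$ is zero as well. By Lemma~\ref{lem:filtration}, $4\xi_i=0$, which is (S3). Now apply Theorem~\ref{thm:stable}.
\end{proof}

\subsection{Encoding Diophantine equations}

\begin{proposition}\label{prop:forms}
There are an integer $r$ and integral alternating $4$-forms $\omega',\omega''$ on $\Z^r$ such that the set $\{n\in\N\mid\omega'+n\omega''\text{ is bipartite}\}$ is not recursive.
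\end{proposition}

The proof has two ingredients. The first expresses a Diophantine system by alternating $2$-forms. The second is a generic form that nearly determines the two summands $W$ and $W'$.

\begin{lemma}\label{lem:two-forms}
There are a non-recursive set $\cS\subseteq\N$, a finitely generated free abelian group $U=X\oplus Y$ in which $X$ has a basis $x_1,x_2$, and integral alternating $2$-forms $\beta_1^n,\dots,\beta_m^n$ on $U$ depending affinely on $n$, with the following property. We have $n\in\cS$ if and only if there are $v_1\in x_1+Y$ and $v_2\in x_2+Y$ such that $\beta_k^n(v_1,v_2)=0$ for all $k$.
\end{lemma}

\begin{proof}
Every recursively enumerable set is Diophantine \cite{Mat70,Dav73}. Let $\cS$ be such a set that is not recursive. Introduce new variables to lower all degrees to two, and homogenise. We obtain finitely many integral quadratic forms in variables $z_0,\dots,z_d$ that have a common integral zero with $z_0=1$ and $z_1=n$ exactly when $n\in\cS$. Add the form $z_0z_1-nz_0^2$ to the list. Now $n\in\cS$ exactly when the forms on the list have a common integral zero with $z_0=1$.

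Let $U:=\Z^{d+1}\oplus\Z^{d+1}$, with coordinates $y_0,\dots,y_d$ and $y_0',\dots,y_d'$. Let $x_1,x_2$ be the basis vectors corresponding to $y_0,y_0'$, and let $Y$ be spanned by the other basis vectors. For the $\beta_k^n$, take the forms
\[
y_0\wedge y_j\quad\text{and}\quad y_0\wedge y_j'-y_j\wedge y_0'\qquad(1\leq j\leq d),
\]
together with $\sum c_{ij}\,y_i\wedge y_j'$ for each quadratic form $\sum c_{ij}z_iz_j$ on the list.

Let $v_1\in x_1+Y$ and $v_2\in x_2+Y$, and put $z_j:=y_j(v_1)$, so that $z_0=1$. The first two families vanish on $(v_1,v_2)$ if and only if $y_j(v_2)=0$ and $y_j'(v_2)=z_j$ for all $j$. In that case the remaining forms take the values $\sum c_{ij}z_iz_j$. So a pair $(v_1,v_2)$ as in the statement gives a common zero $z$. Conversely, a common zero $z$ with $z_0=1$ gives the pair $v_1=(z,0)$, $v_2=(0,z)$.
\end{proof}

\begin{lemma}\label{lem:generic}
Fix positive integers $u$ and $m$. The following hold for all large $\rho$.
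\begin{enumerate}[(i)]
\item There is an integral alternating $4$-form $\psi$ on $\Z^\rho\oplus\Z^\rho$ that vanishes on both summands, such that every rational subspace of dimension at least $\rho-u-1$ on which $\psi$ vanishes is contained in one of the two summands $\Q^\rho$.
\item There are integral alternating $2$-forms $\alpha_1,\dots,\alpha_m$ on $\Z^{\rho-2}$ whose restrictions to each rational subspace of codimension at most $u$ are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\C$ and show in each case that the unsuitable choices lie in a proper subvariety. This suffices, because the integral points of an affine space are Zariski dense.

(i) Call the two summands $B$ and $D$, and let $\mathcal{F}$ be the space of $4$-forms vanishing on both. Put $\delta:=\rho-u-1$. A subspace that lies in neither summand contains a vector that lies in neither. So we need only rule out subspaces $S$ of dimension exactly $\delta$. Stratify these by $i:=\dim(S\cap B)$ and $j:=\dim(S\cap D)$. By symmetry we may assume that $i\geq j$. Put $k:=\delta-i$, so that $k\geq1$. By choosing first $S\cap B$ and then $S$, we see that the stratum has dimension at most
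\[
i(\rho-i)+2\rho k\leq(u+4)k\rho.
\]

The annihilator of the image of the restriction map $\mathcal{F}\to\Lambda^4S^*$ is $\Lambda^4S\cap(\Lambda^4B\oplus\Lambda^4D)$. Suppose that $b+d\in\Lambda^4S$, with $b\in\Lambda^4B$ and $d\in\Lambda^4D$. Contracting with triples of covectors that vanish on $D$ shows that all threefold contractions of $b$ lie in $S$. Hence $b\in\Lambda^4(S\cap B)$, and likewise $d\in\Lambda^4(S\cap D)$. So vanishing on $S$ imposes
\[
\binom{\delta}{4}-\binom{i}{4}-\binom{j}{4}
\]
independent conditions on $\mathcal{F}$. This number is at least $k\binom{i}{3}$ if $i\geq\delta/2$, and at least $\frac78\binom{\delta}{4}$ if $i<\delta/2$. For large $\rho$ it is therefore at least $ck\rho^3$, for an absolute constant $c>0$, and so it exceeds the dimension of the stratum. Thus the forms that vanish on some $S$ in the stratum make up a constructible set of dimension less than $\dim\mathcal{F}$. There are finitely many strata, which proves (i).

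(ii) It is enough to consider subspaces of dimension exactly $\nu:=\rho-2-u$. They form a Grassmannian of dimension $u\nu$. The $m$-tuples whose restrictions to a given such subspace are dependent have codimension $\binom{\nu}{2}-m+1$. This exceeds $u\nu$ for large $\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forms}]
Take $\cS$, $U=X\oplus Y$ and $\beta_1^n,\dots,\beta_m^n$ from Lemma~\ref{lem:two-forms}. Let $u$ be the rank of $U$, and take $\rho>u+1$ large enough for Lemma~\ref{lem:generic}. Put
\[
L:=C\oplus D\oplus U,\qquad\text{where }C:=\Z^{\rho-2}\text{ and }D:=\Z^\rho,
\]
so that $L$ has rank $r:=2\rho-2+u$. Regard $\psi$ as a form on $L/Y=(C\oplus X)\oplus D$, and the $\alpha_k$ as forms on $C$. Pull all the forms back to $L$ along the coordinate projections, and define
\[
\omega_n:=\psi+\sum_{k=1}^m\alpha_k\wedge\beta_k^n.
\]
This has the shape $\omega'+n\omega''$. We show that $\omega_n$ is bipartite if and only if $n\in\cS$.

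If $n\in\cS$, take $v_1,v_2$ as in Lemma~\ref{lem:two-forms}. Then $L$ is the direct sum of $W:=C\oplus\langle v_1,v_2\rangle$ and $W':=D\oplus Y$. The form $\psi$ vanishes on both. The $\beta_k^n$ vanish on $W$, and the $\alpha_k$ vanish on $W'$. So $\omega_n$ is bipartite.

For the converse, put $K:=C\oplus D$.

\begin{claim}
If $\omega_n$ vanishes on a subgroup $W\subseteq L$ of rank at least $\rho-1$, then $W\subseteq C\oplus U$ or $W\subseteq D\oplus Y$.
\end{claim}

The subgroup $W\cap K$ has rank at least $\rho-u-1>0$. For $v\in W$, the subgroup $S:=(W\cap K)+\Z v$ projects to a cyclic subgroup of $U$. So the $\beta_k^n$ vanish on $S$, and therefore $\psi$ does too. The image of $S$ in $L/Y$ contains a copy of $W\cap K$. By Lemma~\ref{lem:generic}(i), this image lies in $C\oplus X$ or in $D$. Which of the two occurs is determined by $W\cap K$, and so does not depend on $v$. This proves the claim.

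Now suppose that $L=W\oplus W'$, with $\omega_n$ vanishing on both summands. One of them has rank at least $r/2\geq\rho-1$, so the claim applies to it. It therefore has rank at most $\rho+u-2$. Thus the other summand has rank at least $\rho$, and the claim applies to that one too. Since $W$ and $W'$ generate $L$, we may assume that $W\subseteq C\oplus U$ and $W'\subseteq D\oplus Y$.

As $W'$ projects to zero in $X$, the subgroup $W$ projects onto $X$. Choose $v_1,v_2\in W$ projecting to $x_1,x_2$. For $c,c'\in W\cap C$ we have
\[
0=\omega_n(c,c',v_1,v_2)=\sum_k\alpha_k(c,c')\,\beta_k^n(v_1,v_2),
\]
because $\psi$ vanishes on $C\oplus U$, and $c,c'$ project to zero in $U$. The subgroup $W\cap C=W\cap K$ has corank at most $u$ in $C$. By Lemma~\ref{lem:generic}(ii), $\beta_k^n(v_1,v_2)=0$ for all $k$. Applying Lemma~\ref{lem:two-forms} to the components of $v_1$ and $v_2$ in $U$, we conclude that $n\in\cS$.
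\end{proof}

\subsection{Realising the forms}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Take $r$, $\omega'$ and $\omega''$ from Proposition~\ref{prop:forms}, and let $T^r=B\Z^r$ be the torus. Alternating $4$-forms on $H^1(T^r;\Z)$ are the same as elements of $H_4(T^r)$. So sums of coordinate $4$-tori give classes $\xi',\xi''\in\wt\Omega_4^{\spin}(T^r)$ whose fundamental classes are $\omega'$ and $\omega''$. By surgery, represent $4\xi'$ and $4\xi''$ by connected spin manifolds $M'$ and $M''$ whose maps to $T^r$ are isomorphisms on fundamental groups.

We now form iterated $1$-skeleton sums, as in \cite{KPT}. Let $B:=\natural_r(S^1\times D^3)$, with a fixed spin structure. Embed $B$ in $M'$, and embed $B$ and $-B$ disjointly in $M''$, so that each embedding induces the standard surjection from the free group onto $\Z^r$. By twisting the $1$-handles, we arrange that the embeddings preserve spin structures. Let $C'$ and $C''$ be the complements of the interiors of the images. Then $\partial C'=-\partial B$ and $\partial C''=\partial B\sqcup-\partial B$. Define
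\[
M_n:=C'\cup\underbrace{C''\cup\dots\cup C''}_{n}\cup\,B.
\]

By general position, $C'$ and $C''$ have fundamental group $\Z^r$. Each of their boundary components induces the standard surjection onto it. So $\pi_1(M_n)\cong\Z^r$ by van Kampen's theorem. Attaching $n$ copies of $B\times[0,1]$ gives a spin bordism over $T^r$ from the disjoint union of $M'$ and $n$ copies of $M''$ to $M_n$. Hence $M_n$ represents $4(\xi'+n\xi'')$, it has signature zero, and $\omega_{M_n}=4(\omega'+n\omega'')$. By Proposition~\ref{prop:free-abelian}, $M_n\#(S^2\times S^2)$ embeds if and only if $\omega'+n\omega''$ is bipartite.

Fix a smooth triangulation of $\partial B$. Extend it, once and for all, to smooth triangulations of the three manifolds $C'$, $C''$ and $B\#(S^2\times S^2)$, with the boundary a full subcomplex of each. Gluing copies of these produces a combinatorial triangulation of $M_n\#(S^2\times S^2)$ that can be computed from $n$. An algorithm as in the theorem would thus decide membership in the non-recursive set of Proposition~\ref{prop:forms}, which is impossible.
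\end{proof}

\end{document}
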